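\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mct}{\cM_g^{\mathrm{ct}}}
\newcommand{\Aind}{\cA_g^{\mathrm{ind}}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\mdc}{mdc}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qu}[thm]{Question}
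\theoremstyle{definition}
\newtheorem{dfx}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conv}{Convention}

\begin{document}

\title[Finite correspondences on $\cA_{\lowercase{g}}$]{Finite correspondences on the moduli space of complex abelian varieties}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the finite self-correspondences, with arbitrary ramification, of the moduli space $\cA_g$ of complex principally polarized abelian varieties of dimension $g\ge3$: they are exactly the Hecke correspondences. The same holds for every simple Shimura variety whose Baily--Borel boundary has at least half its dimension, and it fails for $g\le 2$. We also show that two Hodge-generic families of abelian varieties with enough moduli are isogenous if they have the same bad reduction, and we find the optimal number of moduli. This has consequences for multivalued maps on moduli spaces of curves.
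\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multivalued maps and modular correspondences}
A \emph{multivalued map} from a complex variety $X_1$ to a complex variety $X_2$ is an irreducible closed subvariety $Z\subseteq X_1\times X_2$ such that $\pr_1:Z\to X_1$ is finite and surjective. Its \emph{image} is the closure of $\pr_2(Z)$, and it is \emph{dominant} if its image is $X_2$. If $\pr_2$ is finite and surjective as well, then $Z$ is a \emph{finite correspondence}. Both projective and affine varieties have a great many of these.

\begin{ex}\label{ex:noether}
Let $X$ be projective of dimension $n>0$, and let $q:X\to\PP^n$ be finite. For every automorphism $\gamma$ of $\PP^n$, the $n$-dimensional components of $\{(x,y)\mid q(y)=\gamma q(x)\}$ are finite self-correspondences of $X$. We obtain uncountably many in this way. For affine $X$ the same construction works with a finite map $q:X\to\CC^n$.
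\end{ex}

A Shimura variety $X=\Gamma\backslash D$ carries a countable collection of finite self-correspondences of arithmetic origin, the \emph{modular} or \emph{Hecke} correspondences. The problem we consider is to recognize them among all finite correspondences.

If both projections are unramified, then the correspondence lifts to an automorphism of $D$ that commensurates $\Gamma$, and so it is modular \cite{Bor66}. In rank at least two, the metric rigidity theorems of Mok \cite{Mok87} and To \cite{To89} apply as soon as one projection is unramified. Clozel and Ullmo \cite{CU03} allowed ramification, and asked whether a correspondence that preserves the invariant measure must be modular. They proved this for curves, and Mok and Ng \cite{MN12} proved it for all irreducible $D$. By Example~\ref{ex:noether}, some such hypothesis is necessary for compact $X$, whatever its rank.

In this paper we show that no hypothesis is needed when the boundary of $X$ is large. As far as we know, this had not been established for any Shimura variety.

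\begin{conv}
Varieties are complex and irreducible, subvarieties are closed, and moduli spaces are coarse. When we speak of the dimension or of the Hodge-genericity of a constructible set, we refer to its closure.
\end{conv}

\subsection{Multivalued self-maps of $\cA_g$}
Let $\cA_g$ be the moduli space of principally polarized abelian varieties (ppav) of dimension $g$. Every compact subvariety of $\cA_g$ is easily seen to be the image of a multivalued self-map. Keel and Sadun \cite{KS03} showed that the largest dimension $\mdc(\cA_g)$ of a compact subvariety is smaller than $g(g-1)/2$ for $g\geq3$. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite[Theorem B]{GMST} found its value:
\[
\mdc(\cA_g)=\max\left(g-1,\ \left\lfloor \lfloor g/2\rfloor^2/4\right\rfloor\right).
\]
Our first result is that only Hecke correspondences have a larger image.

\begin{mthm}\label{thm:A}
Let $g\ge 3$. A multivalued map from $\cA_g$ to itself is either a Hecke correspondence, or has image of dimension at most $\mdc(\cA_g)$, and this bound is attained. In particular, every finite self-correspondence of $\cA_g$ is a Hecke correspondence.
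\end{mthm}

The last assertion is false for $g=1$ and $g=2$, see Example~\ref{ex:small}.

\subsection{Other Shimura varieties}
We call a connected Shimura variety $X$ \emph{simple} if its adjoint group is $\QQ$-simple. We denote by $X^*$ its Baily--Borel compactification and by $\partial X=X^*\setminus X$ the boundary. For non-compact $X$ we put
\[
c(X)=\dim X-\dim\partial X,
\]
so that $c(\cA_g)=g$.

\begin{mthm}\label{thm:B}
Let $X$ be a simple Shimura variety.
\begin{itemize}
\item[(i)] If $\dim\partial X\ge\frac12\dim X$, then every dominant multivalued map from $X$ to itself is a modular correspondence. More generally, so is every dominant multivalued map from $X$ to a non-compact simple Shimura variety $X'$ with $c(X')\le\dim\partial X$.
\item[(ii)] If $\partial X$ is finite, then $X$ has dominant multivalued self-maps that are not modular.
\end{itemize}
\end{mthm}

The first assertion of (i) applies to Hilbert--Siegel varieties of genus at least $3$ over any totally real field. It also applies to Hermitian forms over an imaginary quadratic field, of signature $(p,q)$ with $p\ge4$ and $q\ge3$. Part (ii) applies to Hilbert modular varieties. The inequality in (i) cannot be weakened, because $\dim\cA_2=3$ and $\dim\partial\cA_2=1$. We do not decide what happens for the other varieties with $0<\dim\partial X<\frac12\dim X$.

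\begin{rem}
If $c(X)\ge2$, then it is enough to assume that the multivalued map $Z$ is analytic. Indeed, pass to torsion-free levels and normalize $Z$. The branch divisor of $Z\to X$ extends to $X^*$ by the Remmert--Stein theorem. Hence $Z$ is algebraic by Riemann's existence theorem, and its map to $X'$ is algebraic by \cite{Bor72}.
\end{rem}

\subsection{Families with the same degenerations}
The rigidity statements above come from a result in which neither projection needs to be dominant.

\begin{mthm}\label{thm:C}
Let $X_1,X_2$ be non-compact simple Shimura varieties, and let $Z\subseteq X_1\times X_2$ be a subvariety. Assume that
\begin{itemize}
\item[(a)] $\pr_i(Z)$ is Hodge-generic in $X_i$ and has dimension at least $c(X_i)$, for $i=1,2$;
\item[(b)] $\dim Z\ge c(X_1)+c(X_2)$.
\end{itemize}
If $\pr_1:Z\to X_1$ is proper, then $Z$ is contained in a modular correspondence.
\end{mthm}

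For instance, every isomorphism between two Hodge-generic subvarieties of $\cA_g$ of dimension at least $2g$ is induced by a Hecke correspondence.

For Siegel modular varieties, the properness of $\pr_1$ means that the second abelian variety degenerates only where the first one does. Let $A$ and $B$ be ppav of dimensions $g$ and $h$ over a finitely generated extension $K$ of $\CC$. They determine subvarieties of $\cA_g$, $\cA_h$ and $\cA_g\times\cA_h$, whose dimensions we denote by $m(A)$, $m(B)$ and $m(A,B)$. We say that $A$ is Hodge-generic if the first of these subvarieties is.

\begin{mcor}\label{cor:D}
Assume that $A$ and $B$ are Hodge-generic, and that
\[
m(A)\ge g,\qquad m(B)\ge h,\qquad m(A,B)\ge g+h.
\]
If $B$ has potentially good reduction at every divisorial valuation of $K/\CC$ at which $A$ does, then $A$ and $B$ are isogenous over $\overline K$. For all $g,h\ge1$, the statement becomes false if $g+h$ is replaced by $g+h-1$.
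\end{mcor}

\subsection{Multivalued maps on moduli spaces of curves}
Farb \cite{Far21} proved that, for $g\ge3$ and $h\le g$, the Torelli map is the only nonconstant holomorphic map of orbifolds $\cM_g\to\cA_h$. On finite covers of $\cM_g$ there are other maps, such as the Prym map and the Hecke translates of the Torelli map. Farb proposed the problem of classifying the maps from finite covers to $\cA_g$; see \cite{Zho26} for a result on one particular \'etale cover. Our result allows all finite covers, ramified or not, at the price of a hypothesis on the image. We denote by $\Mct$ the moduli space of curves of compact type.

\begin{mcor}\label{cor:E}
Let $g\ge3$ and $h\geq 1$. Consider multivalued maps to $\cA_h$ whose image is Hodge-generic and has dimension at least $h$.
\begin{itemize}
\item[(i)] If such a map is defined on $\Mct$ and $h\le 2g-3$, then $h=g$, and it is a component of the composition of the Torelli map with a Hecke correspondence.
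\item[(ii)] The smallest $h$ for which such a map exists on $\cM_g$ is $g-1$.
\end{itemize}
Moreover, for $g\ge4$ the identity is the only dominant multivalued map from $\Mct$ to itself.
\end{mcor}

\subsection{Idea of the proof of Theorem~\ref{thm:C}}
Take $X_1=\cA_g$ and $X_2=\cA_h$. If $Z$ lies in no modular correspondence, then it is Hodge-generic in the product. The Ax--Schanuel theorem \cite{MPT19} then provides transverse intersections of $Z$ with translates of given subdomains, as in the work of Khelifa--Urbanik \cite{KU25} and Eterovi\'c--Scanlon \cite{ES}. We intersect $Z$ with a Hecke translate of $\cA_g\times(\cA_1\times\cA_{h-1})$. This gives a variety $V$, proper over $\cA_g$, on which the $j$-invariant is a nonconstant regular function. The same device is used in \cite[Section 4]{GMST} to bound the dimension of compact subvarieties.

Our $V$ is not compact, so the existence of this function is no contradiction. What replaces compactness is the vanishing of the top Chern class $\lambda_g$ of the Hodge bundle on the boundary (see \cite{CMOP}). Suppose that $\dim V=g+1$. The level set $j=\infty$ lies over $\partial\cA_g$, so $\lambda_g$ has degree zero on it, and hence on every level set. On the other hand, $\lambda_g$ is represented, up to a constant, by a semipositive form that detects transversality to the translates of $\{\mathrm{pt}\}\times\HH_{g-1}$ in the Siegel space $\HH_g$. By applying Ax--Schanuel to both factors at once, we can arrange that this form is nonzero on a level set. This is the contradiction.

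\subsection{Structure of the paper}
Section~\ref{sec:shimura} collects what we need about Shimura varieties and their boundary components.

In Section~\ref{sec:class} we construct, on any non-compact simple Shimura variety, a class that plays the role of $\lambda_g$, and we derive from it a constraint on regular functions.

In Section~\ref{sec:AS} we combine this constraint with Ax--Schanuel to prove Theorem~\ref{thm:C} and Theorem~\ref{thm:B}(i).

In Section~\ref{sec:Ag} we deduce Theorem~\ref{thm:A} and the first assertion of Corollary~\ref{cor:D}.

Section~\ref{sec:examples} contains the examples that prove Theorem~\ref{thm:B}(ii) and the sharpness of Corollary~\ref{cor:D}.

In Section~\ref{sec:curves} we prove Corollary~\ref{cor:E}.

\section{Shimura varieties and their boundary}\label{sec:shimura}

In this section we fix notation and record two standard lemmas. Our references are \cite{BB66}, \cite[Chapter III]{AMRT} and \cite{Moo98}.

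\subsection{Special subvarieties of a product}
Let $G$ be an adjoint $\QQ$-simple group whose symmetric space $D$ is Hermitian and of positive dimension. We write $G(\RR)^+$ for the identity component of $G(\RR)$, and $G(\QQ)^+=G(\QQ)\cap G(\RR)^+$; the latter is dense in the former. A \emph{simple Shimura variety} is a quotient $X=\Gamma\backslash D$ by an arithmetic subgroup $\Gamma\subset G(\QQ)^+$. The domain $D$ is open in its compact dual $\check D$, on which $G(\CC)$ acts transitively.

A point of a product of simple Shimura varieties is \emph{Hodge-generic} if it lies in no proper special subvariety. A subvariety is Hodge-generic if its very general point is.

\begin{dfx}
Let $X_i=\Gamma_i\backslash D_i$ be simple Shimura varieties with groups $G_i$. A \emph{modular correspondence} is the image in $X_1\times X_2$ of the graph of a biholomorphism $D_1\to D_2$ induced by a $\QQ$-isomorphism $G_1\to G_2$.
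\end{dfx}

All automorphisms of $\PGSp_{2g}$ are inner. Hence the modular correspondences in $\cA_g\times\cA_g$ are the Hecke correspondences, namely the images of the graphs of the elements of $\GSp_{2g}(\QQ)^+$. They parametrize pairs of isogenous abelian varieties.

\begin{lm}\label{lm:goursat}
Let $X_1,X_2$ be simple Shimura varieties.
\begin{itemize}
\item[(i)] A proper weakly special subvariety of $X_i$ through a Hodge-generic point is a point. A proper weakly special subvariety of $X_1\times X_2$ through a Hodge-generic point is contained in a fiber of $\pr_1$ or of $\pr_2$.
\item[(ii)] If both projections of a subvariety $Z\subseteq X_1\times X_2$ are Hodge-generic, then $Z$ is Hodge-generic or is contained in a modular correspondence.
\end{itemize}
\end{lm}

\begin{proof}
By \cite[Theorem 4.3]{Moo98}, a weakly special subvariety is obtained from a special subvariety $S$ by splitting its adjoint Shimura datum as a product and fixing one coordinate. If it contains a Hodge-generic point, then $S$ is the ambient variety. This proves (i).

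For (ii), the generic Mumford--Tate group $H\subseteq G_1\times G_2$ of $Z$ surjects onto both factors. These are adjoint and $\QQ$-simple, so by Goursat's lemma $H$ is the whole product or the graph of an isomorphism. In the second case, the smallest special subvariety containing $Z$ is a modular correspondence.
\end{proof}

\subsection{Boundary components}
Assume that $X$ is not compact. The boundary $\partial X$ is a finite union of strata $X_F=\Gamma_F\backslash F$, where $F$ is a proper rational boundary component of $D$. We view $F$ inside the closure of $D$ in $\check D$, and denote by $\check F$ its Zariski closure. Since $G$ is $\QQ$-simple, the standard rational boundary components form a chain \cite[Theorem 3.8]{BB66}. Thus, if $F$ has maximal dimension, then every proper rational boundary component has a translate in the closure of $F$.

We denote by $\HH$ the upper half-plane.

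\begin{lm}\label{lm:iota}
For every proper rational boundary component $F$ there is a totally geodesic holomorphic embedding $\iota_F:\HH\times F\to D$ with the following properties.
\begin{itemize}
\item[(i)] It extends to an embedding $\PP^1\times\check F\to\check D$, with $\iota_F(\infty,f)=f$. The subvarieties $\iota_F(\{\tau\}\times\check F)$, for $\tau\in\PP^1$, are $G(\CC)$-translates of $\check F$.
\item[(ii)] For $f\in F$, the image of $\iota_F(iy,f)$ in $X^*$ converges to the image of $f$ as $y\to+\infty$.
\item[(iii)] For every neat $\Gamma$, it descends to a finite morphism $M\times X'_F\to X$, where $M$ is a smooth affine modular curve and $X'_F$ is a finite \'etale cover of $X_F$.
\end{itemize}
\end{lm}

\begin{proof}
Let $P$ be the rational parabolic subgroup that normalizes $F$, and let $U$ be the center of its unipotent radical. By \cite[III.3--III.4]{AMRT}, the choice of a base point of $D$ determines a homomorphism $\varphi:\SL_2(\RR)\to G(\RR)$ with the following properties. It commutes with the Hermitian part $G_h$ of a Levi subgroup $L$ of $P$. Its diagonal torus is the weight cocharacter attached to $L$. Finally, it sends the standard nilpotent element into an open cone of $\mathrm{Lie}\,U(\RR)$, on which $L(\RR)^+$ acts transitively. The orbit of the base point under $\varphi(\SL_2(\RR))\cdot G_h$ gives an embedding that satisfies (i) and (ii).

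After conjugating by an element of $P(\RR)^+$, we may assume that $L$ and the nilpotent element are rational. Then the weight cocharacter is rational. Since an $\mathfrak{sl}_2$-triple is determined by two of its members, $\varphi$ is defined over $\QQ$.

The centralizer $H$ of $\varphi(\SL_2)$ is then a $\QQ$-group, and $H(\RR)^+$ is the almost direct product of $G_h$ and of a compact group that acts trivially on $\iota_F(\HH\times F)$. So $\Gamma_H=\Gamma\cap H(\RR)^+$ is a lattice, and its image in $\Aut(F)$ has finite index in $\Gamma_F$. Put $X'_F=\Gamma_H\backslash F$, and let $M$ be the quotient of $\HH$ by a torsion-free subgroup of finite index of $\SL_2(\ZZ)\cap\varphi^{-1}(\Gamma)$. The immersion $M\times X'_F\to X$ is proper by \cite[Theorem 1.13]{Rag72} and algebraic by \cite{Bor72}.
\end{proof}

For $\gamma\in G(\QQ)^+$, the map $(\tau,f)\mapsto\gamma\,\iota_F(\tau,\gamma^{-1}f)$ has the same properties with respect to $\gamma F$. For $D=\HH_g$ and $F=\HH_{g-1}$, one can take $\iota_F$ to be the block diagonal embedding.

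\section{Semipositive classes that vanish at infinity}\label{sec:class}

In this section $X=\Gamma\backslash D$ is a non-compact simple Shimura variety, and $\Gamma$ is neat. Our goal is Proposition~\ref{prop:function}, which restricts the regular functions on varieties that are proper over $X$.

\subsection{The class of a subdomain}
By a \emph{subdomain} we mean a closed, connected, totally geodesic complex submanifold $Y\subsetneq D$. Its stabilizer in $G(\RR)^+$ acts transitively on it, and it is open in its Zariski closure $\check Y\subset\check D$. Let $a$ be its codimension.

\begin{dfx}
A complex subspace $T\subseteq T_xD$ is \emph{$Y$-transverse} if there is $\gamma\in G(\RR)^+$ such that $x\in\gamma Y$ and $T+T_x(\gamma Y)=T_xD$.
\end{dfx}

This notion is invariant under $G(\RR)^+$, so it makes sense on $X$. It is detected by an invariant form, of the kind called pull-push forms in \cite{TT23}. Fix $x_0\in Y$, with stabilizer $K_0\subset G(\RR)^+$. Let $\xi_1,\dots,\xi_a$ be complex linear forms on $T_{x_0}D$ whose common kernel is $T_{x_0}Y$. We define $\omega_Y$ to be the invariant $(a,a)$-form on $D$ whose value at $x_0$ is
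\[
\int_{K_0}k^*\big(i\xi_1\wedge\bar\xi_1\wedge\dots\wedge i\xi_a\wedge\bar\xi_a\big)\,dk .
\]
We use the same symbol for the induced form on $X$.

\begin{lm}\label{lm:omega}
The form $\omega_Y$ has the following properties.
\begin{itemize}
\item[(i)] Its restriction to a complex tangent subspace $T$ of dimension $a$ is non-negative, and is positive exactly when $T$ is $Y$-transverse.
\item[(ii)] If $Y'$ is a subdomain and $\check Y'$ is disjoint from some $G(\CC)$-translate of $\check Y$, then $\omega_Y|_{Y'}=0$.
\item[(iii)] There is a class $\beta_Y\in H^{2a}(X^*,\CC)$ such that
\[
\beta_Y\cdot [W]=\int_{W\cap X}\omega_Y
\]
for every subvariety $W\subseteq X^*$ of dimension $a$ that meets $X$.
\end{itemize}
\end{lm}

\begin{proof}
(i) We may assume that $T\subseteq T_{x_0}D$. The integrand is non-negative on $T$, and is positive exactly when $T$ is transverse to $k^{-1}Y$. All translates of $Y$ through $x_0$ are of this form.

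(ii) The set of $\gamma\in G(\CC)$ such that $\gamma\check Y$ meets $\check Y'$ is Zariski closed, and by assumption it is not the whole connected group $G(\CC)$. So it has empty interior. A transverse intersection would persist under small changes of $\gamma$. Therefore no tangent space of $Y'$ is $Y$-transverse. By (i), the form $\omega_Y$ vanishes on all $a$-dimensional complex subspaces tangent to $Y'$, and so $\omega_Y|_{Y'}=0$.

(iii) The algebra of invariant forms on $D$ is isomorphic to $H^*(\check D,\CC)$, and is generated by the Chern forms of the homogeneous Hermitian vector bundles. Write $\omega_Y$ as a polynomial in such forms, and let $X^{\mathrm{tor}}\to X^*$ be a smooth toroidal compactification.

Mumford proved that the invariant metric on an automorphic bundle is good on its canonical extension to $X^{\mathrm{tor}}$, and that Chern classes can be computed by the Chern forms of a good metric \cite[Theorems 1.4 and 3.1]{Mum77}. Goodness is preserved under pull-back to a log resolution of the strict transform of $W$. Hence $\int_{W\cap X}\omega_Y$ is the degree, on this strict transform, of the same polynomial in the Chern classes of the canonical extensions. Goresky and Pardon proved that these Chern classes are pull-backs of classes in $H^*(X^*,\CC)$ \cite[Theorems 11.8 and 12.2]{GP02}. We obtain $\beta_Y$ by evaluating our polynomial on their classes.
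\end{proof}

\subsection{Vanishing at infinity}
We fix a class $\beta_Y$ as above for each $Y$.

\begin{dfx}
Let $X^\circ\subseteq X$ be a nonempty Zariski open subset. A subdomain $Y$ of codimension $a$ is \emph{adapted to $X^\circ$} if $\beta_Y\cdot[W]=0$ for every $a$-dimensional subvariety $W\subseteq X^*\setminus X^\circ$.
\end{dfx}

Let $\Aind\subseteq\cA_g$ be the locus of indecomposable ppav. In the Siegel case, the two parts of the next proposition amount to the known vanishing of $\lambda_g$ on the boundary, and of $\lambda_g\lambda_{g-1}$ on the boundary and on the loci of products; compare \cite{Fab99} and \cite{CMOP}.

\begin{prop}\label{prop:adapted}
Adapted subdomains exist in the following cases.
\begin{itemize}
\item[(i)] If $F$ is a proper rational boundary component of maximal dimension, then $Y_F=\iota_F(\{i\}\times F)$ is adapted to $X$. It has codimension $c(X)$.
\item[(ii)] Let $g\ge2$, let $X$ be a neat level cover of $\cA_g$, and let $X^\circ$ be the preimage of $\Aind$. Then $Y=\{\mathrm{diag}(i,i,\tau)\mid\tau\in\HH_{g-2}\}$ is adapted to $X^\circ$. It has codimension $2g-1$.
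\end{itemize}
\end{prop}

\begin{proof}
We first show that any subdomain $Y\subseteq Y_F$ is adapted to $X$, by moving cycles from the boundary into the interior. Let $a$ be the codimension of $Y$. Let $W\subseteq\partial X$ be an $a$-dimensional subvariety, with generic point in the stratum $X_{E}$. Let $M\times X'_{E}\to X$ be the morphism of Lemma~\ref{lm:iota}, and let $M^*$ be the smooth compactification of $M$.

Choose a smooth variety $W'$ with a morphism to $X'_{E}$ such that the composition $W'\to X_{E}$ is generically finite onto a dense subset of $W$. Let $\overline{W'}$ be a smooth compactification with normal crossing boundary. By Borel's extension theorem \cite{Bor72}, the morphism $M\times W'\to X$ extends to
\[
\Phi:M^*\times\overline{W'}\longrightarrow X^*.
\]
By Lemma~\ref{lm:iota}(ii), the cycle $\Phi_*[\{\infty\}\times\overline{W'}]$ is a positive multiple of $[W]$. It is homologous to $\Phi_*[\{m\}\times\overline{W'}]$, where $m\in M$ is the class of $i$. The support of the latter cycle has a dense open subset contained in the image of the subdomain $Y'=\iota_{E}(\{i\}\times E)$. By Lemma~\ref{lm:omega}(iii), it is thus enough to show that $\omega_Y|_{Y'}=0$.

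Now $\check Y'$ is a $G(\CC)$-translate of $\check E$, and so it has a translate contained in $\check F=\iota_F(\{\infty\}\times\check F)$. This is disjoint from $\check Y\subseteq\iota_F(\{i\}\times\check F)$. Lemma~\ref{lm:omega}(ii) gives the vanishing, and (i) follows.

In (ii) we have $Y\subset Y_F$ for $F=\HH_{g-1}$, so only subvarieties of the decomposable locus remain. By invariance, it is enough to show that $\omega_Y$ vanishes on $Y'=\HH_k\times\HH_{g-k}$ for $0<k<g$. Here $\check D$ is the Grassmannian of Lagrangian subspaces of $\CC^{2g}$. The variety $\check Y'$ consists of the Lagrangians $L_1\oplus L_2$ compatible with an orthogonal decomposition $\CC^{2g}=V_1\oplus V_2$. The translates of $\check Y$ are the varieties of Lagrangians that contain a given isotropic plane $\Pi$.

Choose $v_j,w_j\in V_j$ with $\langle v_1,w_1\rangle=1$ and $\langle v_2,w_2\rangle=-1$, and let $\Pi$ be spanned by $v_1+v_2$ and $w_1+w_2$. Then $\Pi$ is isotropic, but its projection to $V_1$ is not. So $\Pi$ lies in no $L_1\oplus L_2$, and Lemma~\ref{lm:omega}(ii) applies again.
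\end{proof}

\subsection{Regular functions on varieties that are proper over $X^\circ$}

\begin{prop}\label{prop:function}
Let $Y$ be adapted to $X^\circ$, let $p:V\to X^\circ$ be a proper morphism from a variety, and let $u$ be a regular function on $V$. If $v\in V$ is a smooth point with $du_v\ne0$, then $dp_v(\ker du_v)$ is not $Y$-transverse.
\end{prop}

\begin{proof}
Suppose that it is, and let $a$ be the codimension of $Y$. Choose a subspace $T\subseteq\ker du_v$ of dimension $a$ with $Y$-transverse image, and a vector $\xi\in T_vV$ with $du_v(\xi)\ne0$. Replace $V$ by a subvariety that is smooth at $v$ and has tangent space $T\oplus\CC\xi$ there. Then $\dim V=a+1$, and $(p,u)$ is an immersion at $v$.

Let $V^*\subseteq X^*\times\PP^1$ be the closure of the image of $(p,u)$. The fibers $V^*_t$ of $V^*\to\PP^1$ are effective $a$-cycles on $X^*$, all in the same homology class. Since $p$ is proper, the image of $V$ is closed in $X^\circ\times\PP^1$. Hence $V^*_\infty$ is supported in $X^*\setminus X^\circ$, and so
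\[
\beta_Y\cdot[V^*_t]=\beta_Y\cdot[V^*_\infty]=0\qquad\text{for all }t\in\PP^1.
\]
For all but finitely many $t$, every component of $V^*_t$ meets $X$, and then the left-hand side is the integral of $\omega_Y$ over $V^*_t\cap X$. By Lemma~\ref{lm:omega}(i) the integrand is non-negative. By continuity it is positive near $p(v)$ if $t$ is close to $u(v)$. This is a contradiction.
\end{proof}

\section{Ax--Schanuel and subvarieties of a product}\label{sec:AS}

In this section we use Ax--Schanuel to produce a function of the kind excluded by Proposition~\ref{prop:function}, and we prove Theorem~\ref{thm:C}.

\subsection{Transverse intersections}

\begin{thm}[Mok--Pila--Tsimerman \cite{MPT19}]\label{thm:AS}
Let $\pi:D\to X$ be the uniformization of a connected Shimura variety. Let $Z\subseteq X$ be a subvariety, and let $Y$ be an irreducible component of the intersection of $D$ with an algebraic subvariety of $\check D$. If $C$ is an irreducible component of $\pi^{-1}(Z)\cap Y$ with
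\[
\dim C>\dim Z+\dim Y-\dim D,
\]
then $\pi(C)$ lies in a proper weakly special subvariety of $X$.
\end{thm}

Let $X_i=\Gamma_i\backslash D_i$, for $i=1,2$, be simple Shimura varieties with $\Gamma_i$ neat, and let $\pi:D_1\times D_2\to X_1\times X_2$ be the projection. The next lemma is a variant of the criteria of \cite{KU25} and \cite{ES}. We prove it in the form that we need.

\begin{lm}\label{lm:transverse}
Let $Y_i\subset D_i$ be subdomains of codimension $a_i$, and let $Z$ be a nonempty Zariski open subset of a Hodge-generic subvariety of $X_1\times X_2$. Assume that
\[
\dim\pr_1(Z)\ge a_1,\qquad\dim\pr_2(Z)\ge a_2,\qquad\dim Z\ge a_1+a_2 .
\]
Then there are $\gamma_i\in G_i(\QQ)^+$ such that $\gamma_1Y_1\times\gamma_2Y_2$ meets $\pi^{-1}(Z)$ transversally at some smooth point.
\end{lm}

\begin{proof}
Put $d=\dim Z$, $d_i=\dim\pr_i(Z)$ and $a=a_1+a_2$. Choose a smooth Hodge-generic point $z=(z_1,z_2)\in Z$ at which the fiber of $\pr_i|_Z$ has dimension $d-d_i$, for $i=1,2$. Let $\tilde z=(\tilde z_1,\tilde z_2)$ be a lift of $z$, and choose $\gamma_i\in G_i(\RR)^+$ with $\tilde z_i\in\gamma_iY_i$. Let $C$ be an irreducible component of $\pi^{-1}(\overline Z)\cap(\gamma_1Y_1\times\gamma_2Y_2)$ through $\tilde z$.

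We claim that $\dim C=d-a$. If not, then $\dim C>d-a\ge0$. By Theorem~\ref{thm:AS} and Lemma~\ref{lm:goursat}(i), one coordinate is constant on $C$, and by symmetry we may assume that $C\subseteq\{\tilde z_1\}\times D_2$. Then $C$ is a component of the intersection of $\gamma_2Y_2$ with the preimage of a subvariety of $X_2$ of dimension $d-d_1$, namely a component of the fiber of $\overline Z$ over $z_1$. Since $z_2$ is Hodge-generic and $\dim C>0$, Theorem~\ref{thm:AS} for $X_2$ gives
\[
\dim C\le d-d_1-a_2\le d-a .
\]
This contradiction proves the claim.

By the claim, there is a germ of complex submanifold of $\pi^{-1}(Z)$ of dimension $a$ that meets $\gamma_1Y_1\times\gamma_2Y_2$ only at $\tilde z$. The local intersection number is positive. Hence, for all $(\gamma'_1,\gamma'_2)$ close to $(\gamma_1,\gamma_2)$, the translate $\gamma'_1Y_1\times\gamma'_2Y_2$ meets the smooth locus of $\pi^{-1}(Z)$. The group $G_1(\RR)^+\times G_2(\RR)^+$ acts transitively on $D_1\times D_2$, so by Sard's theorem almost all of these intersections are transverse. Finally, having a point of transverse intersection is an open condition on $(\gamma'_1,\gamma'_2)$, and $G_i(\QQ)^+$ is dense in $G_i(\RR)^+$.
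\end{proof}

\subsection{A criterion for non-properness}
We prove a slightly more general form of Theorem~\ref{thm:C}, which will also apply to $\cM_g$.

\begin{thm}\label{thm:main}
Let $X_1,X_2$ be non-compact simple Shimura varieties of neat level, and let $Y\subset D_1$ be a subdomain of codimension $a$ that is adapted to $X_1^\circ\subseteq X_1$. Let $Z\subseteq X_1^\circ\times X_2$ be a subvariety that is Hodge-generic in $X_1\times X_2$ and satisfies
\[
\dim\pr_1(Z)\ge a,\qquad\dim\pr_2(Z)\ge c(X_2),\qquad\dim Z\ge a+c(X_2).
\]
Then $\pr_1:Z\to X_1^\circ$ is not proper.
\end{thm}

\begin{proof}
Let $F$ be a proper rational boundary component of $D_2$ of maximal dimension, so that $Y_F=\iota_F(\{i\}\times F)$ has codimension $c(X_2)$. Apply Lemma~\ref{lm:transverse} to $Y$ and $Y_F$. After replacing $F$ and $\iota_F$ by their translates under $\gamma_2$, we find a smooth point
\[
\tilde z=(\tilde z_1,\iota_F(i,f))\in\pi^{-1}(Z)
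\]
at which $\pi^{-1}(Z)$ meets $\gamma_1Y\times Y_F$ transversally. Put $z=\pi(\tilde z)$. Let $N_1$ and $N_2$ be the normal spaces of $\gamma_1Y$ and $Y_F$ at the two coordinates of $\tilde z$. Transversality means that
\begin{equation}\label{eq:onto}
T_zZ\longrightarrow N_1\oplus N_2
\end{equation}
is surjective. Let $\ell\subseteq N_2$ be the line tangent to $\iota_F(\HH\times F)$, which we identify with $T_i\HH$.

Let $M\times X'_F\to X_2$ be the finite morphism of Lemma~\ref{lm:iota}(iii). Let $v$ be the point of the fiber product $Z\times_{X_2}(M\times X'_F)$ given by $z$ and by the class of $(i,f)$. Since \eqref{eq:onto} is surjective, the fiber product is smooth at $v$, and its tangent space is the preimage of $N_1\oplus\ell$ in $T_zZ$. If $V$ denotes its irreducible component through $v$, then
\begin{equation}\label{eq:onto2}
T_vV\longrightarrow N_1\oplus\ell
\end{equation}
is surjective.

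The curve $M$ is smooth and affine, so it carries a regular function with nonzero differential at the class of $i$. Let $u$ be the pull-back of this function to $V$. Up to a nonzero constant, $du_v$ is the second component of \eqref{eq:onto2}. Thus $du_v\ne0$, and $\ker du_v$ surjects onto $N_1$. In other words, the image of $\ker du_v$ in the tangent space of $X_1$ is $Y$-transverse. By Proposition~\ref{prop:function}, the morphism $V\to X_1^\circ$ is not proper. Since $V\to Z$ is finite, neither is $Z\to X_1^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $Z$ is not contained in a modular correspondence. Then it is Hodge-generic by Lemma~\ref{lm:goursat}(ii). Pass to neat levels, and replace $Z$ by a component of its preimage that dominates it. This changes neither the dimensions, nor the Hodge-genericity, nor the properness of $\pr_1$. By Proposition~\ref{prop:adapted}(i) there is a subdomain of codimension $c(X_1)$ adapted to $X_1$, and Theorem~\ref{thm:main} gives a contradiction.
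\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(i)]
Let $Z\subseteq X\times X'$ be a dominant multivalued map. Both projections are dominant, and
\[
\dim Z=c(X)+\dim\partial X\ge c(X)+c(X').
\]
By Theorem~\ref{thm:C} it is contained in a modular correspondence, and the two have the same dimension. For $X'=X$, the condition $c(X)\le\dim\partial X$ is equivalent to $\dim\partial X\ge\frac12\dim X$.
\end{proof}

\section{Correspondences on $\cA_g$}\label{sec:Ag}

In this section we specialize Theorem~\ref{thm:C} to abelian varieties. The image of a multivalued self-map of $\cA_g$ need not be Hodge-generic, so we use the theorem for targets other than $\cA_g$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $Z\subseteq\cA_g\times\cA_g$ be a multivalued map, and let $S$ be the smallest special subvariety containing $\pr_2(Z)$. We may assume that $\dim S>0$. Splitting the adjoint group of $S$ into $\QQ$-simple factors gives a finite surjective morphism $S_1\times\dots\times S_r\to S$, where the $S_j$ are simple Shimura varieties. Let $Z'\subseteq\cA_g\times\prod_jS_j$ be a component of the preimage of $Z$ that dominates $Z$, and let $Z_j$ be its image in $\cA_g\times S_j$. Then $Z_j$ is a multivalued map from $\cA_g$ to $S_j$. By the minimality of $S$ its image is Hodge-generic. Let $e_j$ be the dimension of this image.

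Put $m_j=\dim S_j$ if $S_j$ is compact, and $m_j=c(S_j)-1$ otherwise. In both cases $S_j$ contains a compact subvariety of dimension $m_j$: in the second case, take a component of a general linear section of $S_j^*$. The product of these subvarieties maps finitely to $\cA_g$. Together with \cite{KS03}, this gives
\begin{equation}\label{eq:mdc}
\sum_j m_j\le\mdc(\cA_g)<\frac{g(g-1)}2 .
\end{equation}
If $e_j\le m_j$ for all $j$, then $\dim\pr_2(Z)\le\sum_je_j\le\mdc(\cA_g)$.

Otherwise some $S_j$ is non-compact and $e_j\ge c(S_j)$. By \eqref{eq:mdc} we have $c(S_j)\le g(g-1)/2$, and so
\[
\dim Z_j=\frac{g(g+1)}2\ge c(\cA_g)+c(S_j).
\]
By Theorem~\ref{thm:C}, the variety $Z_j$ is a modular correspondence. In particular $\dim S_j=\dim\cA_g$. Hence $r=1$ and $S=\cA_g$, and $Z$ is a Hecke correspondence.

To see that the bound is attained, let $W\subset\cA_g$ be a compact subvariety of dimension $m$, and put $n=\dim\cA_g$. Choose finite morphisms $\cA_g^*\to\PP^n$ and $W\to\PP^m$. Multiplication of binary forms is a finite morphism $\PP^m\times\PP^{n-m}\to\PP^n$, so $W\times\PP^{n-m}$ is finite and surjective over $\PP^n$. Take an $n$-dimensional component of $\cA_g\times_{\PP^n}(W\times\PP^{n-m})$. Its image in $\cA_g\times W$ is a multivalued map with image $W$.
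\end{proof}

\begin{proof}[Proof of the first assertion of Corollary~\ref{cor:D}]
Choose a smooth projective model $S$ of $K$ on which the moduli maps of $A$ and $B$ extend to a morphism $\mu:S\to\cA_g^*\times\cA_h^*$. Suppose that $\mu(s)\in\cA_g\times\partial\cA_h$ for some closed point $s$. The order of vanishing at $s$ is then a divisorial valuation at which $A$ has potentially good reduction and $B$ does not. This is excluded. Therefore
\[
Z=\mu(S)\cap(\cA_g\times\cA_h)=\mu(S)\cap(\cA_g\times\cA_h^*)
\]
is proper over $\cA_g$. By Theorem~\ref{thm:C}, we have $g=h$ and $Z$ lies in a Hecke correspondence. So $A$ and $B$ are isogenous over $\overline K$.
\end{proof}

\section{Correspondences that are not modular}\label{sec:examples}

In this section we show that the numerical hypotheses of our results are needed.

\begin{ex}\label{ex:small}
The coarse space $\cA_1$ is the affine line, which has uncountably many automorphisms. By Igusa \cite{Igu62}, we have
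\[
\cA_2^*=\mathrm{Proj}\,\CC[\psi_4,\psi_6,\chi_{10},\chi_{12}],
\]
and the boundary is given by $\chi_{10}=\chi_{12}=0$. Rescaling $\chi_{12}$ gives uncountably many automorphisms of the coarse space $\cA_2$. There are only countably many Hecke correspondences, so the last assertion of Theorem~\ref{thm:A} fails for $g=1,2$.
\end{ex}

Both constructions below use the following observation. We denote by $o$ the point $[1:0:\dots:0]$ of a projective space.

\begin{rem}\label{rem:projection}
If $W$ is a projective variety of dimension $n\ge1$ and $\Sigma\subset W$ is finite, then there is a finite morphism $q:W\to\PP^n$ with $q(\Sigma)\subseteq\{o\}$. Indeed, take $n$ general sections $s_1,\dots,s_n$ of a sufficiently ample line bundle among those that vanish on $\Sigma$. They have finitely many common zeros, and a general section $s_0$ vanishes at none of them. Put $q=[s_0:\dots:s_n]$.
\end{rem}

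\subsection{Shimura varieties with finite boundary}

\begin{proof}[Proof of Theorem~\ref{thm:B}(ii)]
By Example~\ref{ex:noether}, we may assume that $X$ is non-compact of dimension $n\ge2$. Let $\overline X$ be the blow-up of $X^*$ along $\partial X$, with exceptional divisor $E$. Choose a finite morphism $\overline X\to\PP^n$. Multiplication of binary forms gives a finite morphism $\PP^1\times\PP^{n-1}\to\PP^n$, which sends each $\PP^1\times\{x\}$ to a line. Compose it with a general automorphism of $\PP^n$. By Bertini's theorem, the general line of this family then has irreducible preimage in $\overline X$. This preimage meets $E$, since the image of $E$ in $\PP^n$ is a hypersurface.

Let $W$ be the normalization of an $n$-dimensional component of the fiber product $\overline X\times_{\PP^n}(\PP^1\times\PP^{n-1})$, and let $E'\subset W$ be the preimage of $E$. Then $W^\circ=W\setminus E'$ is finite and surjective over $X$. By the above, $E'$ meets the general fiber of $W\to\PP^{n-1}$. So the generic fiber carries a nonconstant rational function $f$ with poles only on $E'$. On $W^\circ$, the poles of $f$ lie over a hypersurface of $\PP^{n-1}$. Multiplying $f$ by a suitable form of degree $k\geq 1$ in the coordinates $x_1,\dots,x_n$ of $\PP^{n-1}$, we obtain a regular section $s$ of the pull-back of $\mathcal O(k)$ to $W^\circ$. For every $t\in\CC^\times$ we get a dominant morphism
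\[
\phi_t=[ts:x_1^k:\dots:x_n^k]:W^\circ\longrightarrow\PP^n\setminus\{o\}.
\]

Let $q:X^*\to\PP^n$ be finite with $q(\partial X)=\{o\}$. Take a component of the fiber product of $\phi_t$ and $q$ that dominates $W^\circ$. Its image $Z_t\subseteq X\times X$ is a dominant multivalued map. Fix $w\in W^\circ$ with $s(w)\ne0$, lying over $x\in X$. Then $Z_t$ contains a point $(x,y_t)$ with $q(y_t)=\phi_t(w)$, and the points $y_t$ are pairwise distinct. Since $x$ has only countably many images under modular correspondences, some $Z_t$ is not modular.
\end{proof}

\subsection{The number of moduli in Corollary~\ref{cor:D}}
We need a Hodge-generic variety of dimension $g$ that is finite over $\cA_g$ and has a nonconstant regular function. The spectral curves of the periodic Toda lattice provide one. Identify $\CC^g$ with the space of polynomials
\[
P=x^{g+1}+u_2x^{g-1}+\dots+u_{g+1}.
\]
Let $Z_0\subseteq\cA_g\times\CC^g$ be the closure of the graph of the rational map that sends $P$ to the Jacobian of the curve $y^2=P(x)^2-1$.

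\begin{lm}\label{lm:toda}
The projection $Z_0\to\cA_g$ is finite, and its image is Hodge-generic.
\end{lm}

\begin{proof}
\emph{Step 1: finiteness.} The projection is affine, so it is enough to show that it is proper. By the valuative criterion, we must show that if a coefficient of $P$ has negative valuation in some discretely valued field, and the curve is smooth, then its Jacobian does not have potentially good reduction.

After a finite extension, let $b$ be a root of $P$ of smallest valuation; this valuation is negative. Write $P(bx)=b^{g+1}Q(x)$. The polynomial $Q$ is monic and integral, it vanishes at $1$, and its roots add up to zero. Hence its reduction $\overline Q$ has at least two distinct roots. Our curve is isomorphic to $y^2=Q(x)^2-b^{-2g-2}$. The special fiber of this normal model consists of the two rational curves $y=\pm\overline Q(x)$, which meet in at least two points. So the dual graph of a semistable model contains a cycle, as required.

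\emph{Step 2: monodromy.} After rescaling $x$ and $y$, the curves $y^2=P(x)^2-\epsilon^2$ with $\epsilon\ne0$ belong to our family. Let $P$ have distinct roots $b_0,\dots,b_g$, and let $\epsilon$ be small. The branch points come in pairs $b_j\pm\epsilon/P'(b_j)+O(\epsilon^2)$. Let $\delta_j$ be the class of the lift, to the sheet $y\approx P(x)$, of a small circle around the $j$-th pair. These classes span a Lagrangian subspace $L$ of the rational homology, and their only relation is $\sum_j\delta_j=0$.

Bring $b_j$ close to $b_k$, and rotate these two roots once around their midpoint. Then $P'(b_j)$ and $P'(b_k)$ each turn once around the origin, so each of the two pairs of branch points makes a full turn in the opposite direction. The resulting braid is therefore $T\,T_j^{-2}T_k^{-2}$, where $T_j$ and $T_k$ are the full twists of the two pairs and $T$ is the full twist of all four points. Each of $T$, $T_j$, $T_k$ lifts to a product of two Dehn twists, along curves with classes $\pm(\delta_j+\delta_k)$, $\pm\delta_j$, $\pm\delta_k$ respectively. Up to sign, the logarithm of the monodromy is thus
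\[
2(\delta_j+\delta_k)^2-4\delta_j^2-4\delta_k^2=-2(\delta_j-\delta_k)^2\ \in\ \Sym^2L\subset\mathfrak{sp}_{2g}.
\]
These elements span $\Sym^2L$.

\emph{Step 3: Hodge-genericity.} The generic Mumford--Tate group is reductive and contains a subgroup of finite index of the monodromy group. So its Lie algebra $\mathfrak h$ contains $\Sym^2L$. Complete a non-degenerate element of $\Sym^2L$ to an $\mathfrak{sl}_2$-triple in $\mathfrak h$, with lowering element $N^-$. This triple grades $\mathfrak{sp}_{2g}$ in degrees $-2,0,2$, and the top piece is $\Sym^2L$. The bottom piece is $(\ad N^-)^2\Sym^2L$, so it lies in $\mathfrak h$ as well. These two pieces generate $\mathfrak{sp}_{2g}$.
\end{proof}

\begin{proof}[Proof of the second assertion of Corollary~\ref{cor:D}]
For $g=h=1$, take elliptic curves over $\CC(j)$ with invariants $j$ and $j+1$. Assume now that $(g,h)\ne(1,1)$.

Let $W\subseteq\cA_h^*$ be a general $h$-dimensional complete intersection of large degree through a Hodge-generic point. It meets the boundary in a finite set. Let $q:W\to\PP^h$ be a finite morphism that sends this set to $o$, as in Remark~\ref{rem:projection}. The morphism
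\[
\phi:Z_0\times\PP^{h-1}\to\PP^h\setminus\{o\},\qquad
(z,[x_1:\dots:x_h])\mapsto[u_2(z)x_1:x_1:\dots:x_h]
\]
is dominant. Let $V$ be a component of the fiber product of $\phi$ and $q$ that dominates $Z_0\times\PP^{h-1}$. It has dimension $g+h-1$, and by Lemma~\ref{lm:toda} it is proper over $\cA_g$. It maps dominantly to $W\cap\cA_h$. Moreover $V\to\cA_g\times\cA_h$ has finite fibers, because a point of $W\setminus q^{-1}(o)$ determines $[x_1:\dots:x_h]$.

Over a finite extension of $\CC(V)$ we obtain Hodge-generic ppav $A$ and $B$, with $m(A)=g$, $m(B)=h$ and $m(A,B)=g+h-1$. By properness, $B$ has potentially good reduction wherever $A$ does. If they were geometrically isogenous, then we would have $g=h$ and $m(A,B)=m(A)$, and so $g=h=1$.
\end{proof}

\section{The moduli space of curves}\label{sec:curves}

In this section we prove Corollary~\ref{cor:E}, and we point out a case that our method does not reach. We use that the Torelli maps $\Mct\to\cA_g$ and $\cM_g\to\Aind$ are proper, with Hodge-generic image of dimension $3g-3$.

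\begin{proof}[Proof of Corollary~\ref{cor:E}]
(i) Let $Z$ be the image in $\cA_g\times\cA_h$ of the multivalued map. It is a subvariety, it is proper over $\cA_g$, and
\[
\dim Z=\dim\pr_1(Z)=3g-3\ge g+h.
\]
By Theorem~\ref{thm:C} it is contained in a modular correspondence. Thus $h=g$, and the assertion follows.

(ii) The Prym map of \'etale double covers is a multivalued map from $\cM_g$ to $\cA_{g-1}$. Its image contains the Jacobians of genus $g-1$, as limits at Wirtinger covers. So the image is Hodge-generic and has dimension at least $g-1$.

Conversely, suppose that a map as in the statement exists for some $h\le g-2$. Its image $Z\subseteq\Aind\times\cA_h$ is proper over $\Aind$. Since $h\ne g$, it is Hodge-generic by Lemma~\ref{lm:goursat}(ii). Moreover
\[
\dim Z=\dim\pr_1(Z)=3g-3\ge(2g-1)+h.
\]
After passing to neat levels, this contradicts Theorem~\ref{thm:main} for the subdomain of Proposition~\ref{prop:adapted}(ii).

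For the last assertion, let $Z\subseteq\Mct\times\Mct$ be a dominant multivalued map, and let $(C,C')$ be a very general point of $Z$. Both curves are smooth, and $C$ is very general. By (i), applied to the composition of $Z$ with the Torelli map, there is an isogeny $JC'\to JC$. The image of $C'$ generates $JC$, so it has geometric genus at least $g$, and $C'$ maps birationally onto it. Bardelli and Pirola \cite{BP89} proved that, for very general $C$ of genus $g\ge4$, every curve of geometric genus $g$ on $JC$ is birational to $C$. Hence $C'\cong C$, and $Z$ is the diagonal.
\end{proof}

To apply Theorem~\ref{thm:main} to a self-correspondence of $\cM_g$ in the same way, we would need $3g-1$ moduli, and there are only $3g-3$. So the following remains open.

\begin{qu}
For large $g$, is the identity the only finite self-correspondence of $\cM_g$?
\end{qu}

\end{document}
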